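\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\renewcommand{\phi}{\varphi}

\title{High moments of the sieve and the singular series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of reduced residues in an interval of length $h$ has
Gaussian moments up to order $(\log h)^{1-\epsilon}$, which is the best possible
exponent, and we find the size of larger moments. It follows that the singular
series has mean $1$ over $k$-tuples in $[1,h]$ for $k$ up to
$\exp((\sqrt2-\epsilon)\sqrt{\log h\log\log h})$, with $\sqrt2$ sharp. This
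contains a conjecture of Kuperberg. Assuming the Hardy--Littlewood conjectures,
we also locate the point where the exponential law for prime gaps breaks down.
\end{abstract}

\maketitle

\noindent
Let $q$ be square-free and put $P=\phi(q)/q$. Choose $n$ uniformly at random
modulo $q$, and let $S$ be the number of integers among $n+1,\dots,n+h$ that are
coprime to $q$. Each of them is coprime to $q$ with probability $P$, so
$\E S=hP$. We measure the fluctuations about this mean by
\[
X=X_q=\frac SP-h,\qquad V_k(q;h)=\E X^k,\qquad \|X\|_k=(\E|X|^k)^{1/k}.
\]
How closely does $S$ resemble a sum of $h$ independent random variables?
Hausman and Shapiro \cite{HS} showed that its variance is no larger than
independence would suggest:
\begin{equation}\label{var}
V_2(q;h)\le h/P .
\end{equation}
In settling a conjecture of Erd\H os on the gaps between reduced residues,
Montgomery and Vaughan \cite{MV} proved that $\E(S-hP)^k\ll_k (hP)^{k/2}+hP$.
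Montgomery and Soundararajan \cite{MS} refined their method to give
\begin{equation}\label{MS}
V_k(q;h)=\mu_kV_2(q;h)^{k/2}+O_k\big(h^{k/2-1/(7k)}P^{-2^k-k/2}\big),
\end{equation}
where $\mu_k=1\cdot3\cdots(k-1)$ for even $k$ and $\mu_k=0$ for odd $k$. Thus
every fixed moment is Gaussian when $V_2$ is about $h$. The right power of $h$ in
the odd moments was obtained by Bloom and Kuperberg \cite{BK}.

To study rare events, or long tuples of primes, one must let $k$ grow with $h$.
How fast may it grow? When $q$ is divisible by the small primes, the error term
in \eqref{MS} is useless once $k$ is of size $\log\log h$, whatever the implied
constant. Some restriction is necessary, because Maier \cite{Ma} found that there
are intervals in which the sieve leaves far too many or too few integers. His
discovery was developed in \cite{FGHM} and by Granville and Soundararajan
\cite{GSu}, who observed in their \S6a that it limits the uniformity of the
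Gaussian moments. Montgomery and Soundararajan draw attention to this limitation
immediately after stating \eqref{MS}.

We shall see that Maier's irregularities are the only obstruction. Throughout we
write $L=\log h$ and take $h$ to be large. Implied constants may depend on the
fixed quantities $\epsilon$ and $A$, and $o(1)$ terms are uniform in the ranges
stated.

\begin{theorem}\label{T1}
Fix $0<\epsilon\le10^{-4}$ and $A\ge1$. Uniformly for $1/P\le L^A$ and natural
numbers $k\le L^{1-\epsilon}$ we have
\[
V_k(q;h)=\mu_kV_2(q;h)^{k/2}+O\big(h^{k/2-\epsilon^2/3}\big).
\]
\end{theorem}

In this range $L^k=h^{o(1)}$. So for even $k$ we have an asymptotic formula, with
a power saving independent of $k$, as soon as $V_2\gg h/L^A$. This holds for
instance when $q$ is divisible by the primes in $(2h,4h]$, each of which
contributes $h(p-h)/(p-1)^2$ to $V_2$.

\begin{theorem}\label{T2}
Fix $\epsilon>0$ and $A\ge1$. Suppose that $1/P\le L^A$, and that $k$ is an
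integer with $L\le k\le\exp(L^{1-\epsilon})$. Put $u=L/\log(kL)$. Then
\[
\|X\|_k\le h\,u^{-(1+o(1))u},
\]
and equality holds if $q$ is divisible by every prime up to $kL$.
\end{theorem}

For $k=\lceil L^a\rceil$ with $a>1$ this gives $\|X\|_k=h^{a/(a+1)+o(1)}$, while a
Gaussian would give $h^{1/2+o(1)}$. Hence the exponent $1-\epsilon$ in
Theorem~\ref{T1} cannot be replaced by $1+\epsilon$. After proving these results
we apply them to the singular series (Theorem~\ref{T8} and Corollary~\ref{C10}),
to gaps between primes (Theorem~\ref{T9}), and to a random model of the primes
(Corollary~\ref{C11}).

We expand $X$ in products of centred indicator functions, the device used to
compute moments of $\omega(n)$ in \cite{GSe}. Let $f_p(m)=1_{p|m}-1/p$, and for
$d\mid q$ put
\[
g_p(m)=-\frac p{p-1}f_p(m),\qquad g_d(m)=\prod_{p|d}g_p(m),\qquad
F_d=\sum_{m=1}^hg_d(n+m).
\]
Since $1+g_p(m)=\frac p{p-1}1_{p\nmid m}$, we have
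\[
X=\sum_{j\ge1}Y_j,\qquad\text{where}\qquad
Y_j=\sum_{\substack{d|q\\ \omega(d)=j}}F_d .
\]
The residues of $n$ modulo the primes $p\mid q$ are independent, and $F_d$ has
mean zero in each residue with $p\mid d$. Therefore $\E F_{d_1}\cdots F_{d_k}=0$
unless $d_1\cdots d_k$ is square-full, and $\E(X_q\mid n\bmod q_0)=X_{q_0}$ for
$q_0\mid q$. The theorems rest on two propositions, of which the first handles
the $d$ with many prime factors.

\begin{proposition}\label{P3}
Let $k\ge2$ and $j\ge1$ be integers. Put $\ell=1+\log(1/P)$ and
\[
a_j=h\frac{(3\ell)^j}{j!}+\frac{(\e k)^j}{P^2}.
\]
Then
\begin{equation}\label{levels}
\|Y_j\|_k^2\le(12k)^ja_j
\qquad\text{and}\qquad
\Big\|\sum_{i\ge j}Y_i\Big\|_k\le\frac{a_j}P .
\end{equation}
If no prime factor of $q$ exceeds $z$, and $j\le z$, then for every $n$
\begin{equation}\label{sup}
|X|\le\frac hP\,\frac{(3\ell)^j}{j!}+\frac2{P^3}\Big(\frac{3\e z}j\Big)^j .
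\end{equation}
\end{proposition}

For the remaining $d$ we use Fourier series, as in \cite{MV}. Set
\[
\eta=10^{-4},\qquad J=\lfloor\eta L/\log L\rfloor,\qquad Z=Y_1+\dots+Y_J .
\]
Let $\mathcal F$ be the set of reduced fractions $\alpha=a/d$ modulo $1$ with
$d\mid q$ and $1\le\omega(d)\le J$. As $g_d$ is $\mu(d)/\phi(d)$ times a Ramanujan
sum,
\[
Z=\sum_{\alpha\in\mathcal F}c(\alpha)e(n\alpha),\qquad
c(\alpha)=\frac{\mu(d)}{\phi(d)}\sum_{m=1}^he(m\alpha).
\]
Writing $H(\alpha)=\min(h,1/\|\alpha\|)$, we have
\begin{equation}\label{coef}
H(\alpha)\le d\qquad\text{and}\qquad
|c(\alpha)|\le\frac{H(\alpha)}{Pd}\le\frac1P .
\end{equation}
Call $(\alpha_1,\dots,\alpha_r)\in\mathcal F^r$ \emph{unpaired} if
$\alpha_1+\dots+\alpha_r=0$ but $\alpha_i+\alpha_j\ne0$ whenever $i\ne j$.

\begin{proposition}\label{P4}
Let $B_r$ be the sum of $|c(\alpha_1)\cdots c(\alpha_r)|$ over all unpaired
$r$-tuples. If $1/P\le L^A$ and $1\le r\le L$, then $B_r\le h^{(1/2-\eta)r}$.
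\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{T1}]
Let $2\le k\le2L^{1-\epsilon}$, and note that $L^{O(k)}=h^{o(1)}$. We first bound
$X-Z$. Put $J'=\lfloor\frac12(1+\epsilon)L/\log L\rfloor$. If $J<j\le J'$ and
$j=tL/\log L$, then
\[
(3\ell)^j=h^{o(1)},\qquad j!=h^{t+o(1)},\qquad k^j\le h^{(1-\epsilon)t+o(1)}.
\]
Since $\epsilon\le\eta\le t\le(1+\epsilon)/2$, the first bound in \eqref{levels}
gives
\[
\|Y_j\|_k^2\le h^{1-\epsilon t+o(1)}+h^{2(1-\epsilon)t+o(1)}
\le h^{1-\epsilon^2+o(1)}.
\]
The second bound shows that the terms with $j\ge J'$ together have norm at most
$h^{(1-\epsilon)/2+o(1)}+h^{(1-\epsilon^2)/2+o(1)}$. Hence
\begin{equation}\label{XZ}
\|X-Z\|_k\le h^{(1-\epsilon^2)/2+o(1)} .
\end{equation}

Next, $\E Z^k$ is the sum of $c(\alpha_1)\cdots c(\alpha_k)$ over the $k$-tuples
with sum zero. Put $W=\E Z^2=\sum|c(\alpha)|^2$, so that $W\le V_2\le h/P$. From
each tuple remove pairs $\{\alpha,-\alpha\}$ for as long as possible. If anything
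is left it is an unpaired tuple, and by Proposition~\ref{P4} these cases
contribute at most
\[
\sum_{r=1}^k\binom kr\mu_{k-r}W^{(k-r)/2}B_r\le h^{k/2-\eta+o(1)}.
\]
The other tuples exist only for even $k$. They consist of $k/2$ pairs
$\{\beta_s,-\beta_s\}$, and have weight $\prod_s|c(\beta_s)|^2\ge0$. Summing over
the $\mu_k$ pairings of the indices shows that they contribute at most
$\mu_kW^{k/2}$. If $\beta_s\ne\pm\beta_t$ for all $s\ne t$, then the tuple
determines the pairing. So by \eqref{coef} they contribute at least
$\mu_k(W^{k/2}-k^2P^{-2}W^{k/2-1})$. Therefore
\begin{equation}\label{Zk}
\E Z^k=\mu_kW^{k/2}+O\big(h^{k/2-\eta+o(1)}\big).
\end{equation}

Now let $2\le k\le L^{1-\epsilon}$; the case $k=1$ is trivial. Applying
\eqref{Zk} to whichever of $k$ and $k+1$ is even, we find that
$\|Z\|_k^{k-1}\le h^{(k-1)/2+o(1)}$. Thus \eqref{XZ} yields
\[
|\E X^k-\E Z^k|\le k\|X-Z\|_k\big(\|X-Z\|_k+\|Z\|_k\big)^{k-1}
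\le h^{k/2-\epsilon^2/2+o(1)} .
\]
Finally $V_2-W=\|X-Z\|_2^2\le h^{1-\epsilon^2+o(1)}$, so we may replace $W$ by
$V_2$ in \eqref{Zk} at an acceptable cost.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{T2}]
We have $L^\epsilon/2\le u\le L$ and $\ell\ll\log L$. Put $j_0=\lfloor u\rfloor$.
Then $k^{j_0}\le k^u=hL^{-u}\le hu^{-u}$, and so $a_{j_0}\le hu^{-(1+o(1))u}$.
Since $k\ge j_0$, the quantity $(12k)^ja_j$ increases with $j$ for $j\le j_0$.
By \eqref{levels},
\[
\|X\|_k\le j_0\big((12k)^{j_0}a_{j_0}\big)^{1/2}+a_{j_0}/P\le hu^{-(1+o(1))u}.
\]

For the lower bound let $q_0=\prod_{p\le z}p$ and $v=L/\log z$, where we assume
that $v$ exceeds a fixed power of $L$ and that $v=o(\sqrt z)$. We claim that
\begin{equation}\label{maier}
\max_nX_{q_0}\ge hv^{-(1+o(1))v}.
\end{equation}
We quote Corollary~1.1 of \cite{GSu}. There is a constant $c>0$ such that, for
large $w\ll\sqrt z$, some interval $I$ of length $|I|\ge z^w$ contains at least
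$(1+\Delta)|I|\phi(q_0)/q_0$ integers coprime to $q_0$, where
$\Delta=(c/(w\log w))^w$.

Take $w=(1+\xi)v$ with $\xi>0$ small and fixed. Then
$\Delta=v^{-(1+\xi+o(1))v}$, and since $z\ge v^2$ we have
$\Delta|I|\ge hv^{-(1-\xi+o(1))v}$. Cut $I$ into blocks of $h$ consecutive
integers and one shorter block. By \eqref{sup} with $j=\lfloor v\rfloor$, the
value of $|X_{q_0}|$ on the shorter block (defined with its own length) is at
most $hv^{-(1+o(1))v}=o(\Delta|I|)$. Hence $X_{q_0}\ge\Delta h/2$ on one of the
full blocks. Letting $\xi\to0$ proves \eqref{maier}.

Now choose $z=ku\le kL$. Then $v\sim u$ and
$v/\sqrt z\ll\sqrt{u/k}\le(\log L)^{-1/2}$. As $q_0\mid q$ and $q_0\le\e^{2z}$,
\[
\|X_q\|_k\ge\|X_{q_0}\|_k\ge\e^{-2u}\max_nX_{q_0}\ge hu^{-(1+o(1))u}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
Everything will be bounded in terms of
\[
M_j=\sum_{m=1}^h\ \sum_{\substack{d|q\\ \omega(d)=j}}|g_d(n+m)| .
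\]
We have $|g_p(m)|\le1_{p|m}+2/p$ and $\E|g_p(n+m)|=2/p$. Let $D\mid q$, and let
$N(D)$ be the number of divisors of $D$ with at most $j$ prime factors. Then
\begin{align}
\E(M_j\mid n\bmod D)
&\le\sum_{\substack{d|q\\ \omega(d)=j}}\ \sum_{b|(d,D)}\ \sum_{m=1}^h
1_{b|n+m}\prod_{p|d/b}\frac2p\notag\\
&\le\sum_{\substack{d|q\\ \omega(d)=j}}\ \sum_{b|(d,D)}
\Big(\frac hb+1\Big)\prod_{p|d/b}\frac2p
\le h\frac{(3\ell)^j}{j!}+\frac{N(D)}{P^2}.\label{cond}
\end{align}
Here we used $\sum_{p|q}1/p\le\ell$ and $\prod_{p|q}(1+2/p)\le P^{-2}$. If
$\omega(D)\le kj$, then $N(D)\le\sum_{i\le j}\binom{kj}i\le(\e k)^j$, and the
right side of \eqref{cond} is at most $a_j$. For $i<k$, each term in the
expansion of $M_j^i$ is non-negative and depends only on $n$ modulo such a $D$.
Therefore $\E M_j^{i+1}\le a_j\E M_j^i$, and so
\begin{equation}\label{Mj}
\|M_j\|_k\le a_j .
\end{equation}

Grouping the divisors of $q$ by their $j$ largest prime factors, we get
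\[
\sum_{\substack{d|q\\ \omega(d)\ge j}}g_d
=\sum_{\substack{d|q\\ \omega(d)=j}}g_d\prod_{\substack{p|q\\ p<p^-(d)}}(1+g_p),
\]
where $p^-(d)$ is the least prime factor of $d$. The last product lies in
$[0,1/P]$, so $|\sum_{i\ge j}Y_i|\le M_j/P$. With \eqref{Mj} this proves the
second bound in \eqref{levels}.

From $\phi(d)g_d(m)=\sum_{b|d}\mu(b)b\,1_{b|m}$ we see that, for $d>1$,
\begin{equation}\label{Fd}
|F_d|\le\frac1{\phi(d)}\sum_{b|d}b\le3^{\omega(d)} .
\end{equation}
Under the hypotheses of \eqref{sup} we have $N(q)\le(\e z/j)^j$. Use \eqref{Fd}
for $\omega(d)<j$, and bound $M_j$ by \eqref{cond} with $D=q$. This gives
\eqref{sup}.

It remains to bound $Y_j$. Let $U$ be a random variable of mean zero, $U'$ an
independent copy, and $\sigma$ an independent random sign. For any real $a$,
Jensen's inequality and the triangle inequality give
\[
\|a+U\|_k\le\|a+U-U'\|_k=\|a+\sigma(U-U')\|_k\le\|a+2\sigma U\|_k .
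\]
Apply this to each $p\mid q$ in turn, holding all the other variables fixed, with
$U$ the sum of the terms for which $p\mid d$. We obtain
\[
\|Y_j\|_k\le2^j\Big\|\sum_{\omega(d)=j}F_d\prod_{p|d}\sigma_p\Big\|_k,
\]
where the $\sigma_p$ are independent signs. Bonami's inequality \cite{Bon} states
that a multilinear polynomial $G$ of degree $j$ in such signs satisfies
$\|G\|_k\le(k-1)^{j/2}\|G\|_2$. Using it for each fixed $n$, we deduce that
\[
\|Y_j\|_k^2\le(4k)^j\Big\|\sum_{\omega(d)=j}F_d^2\Big\|_{k/2}.
\]
By \eqref{Fd} the sum is at most $3^jM_j$, and \eqref{Mj} completes the proof.
\end{proof}

Now consider an unpaired tuple, with denominators $d_1,\dots,d_r$. Since its sum
is zero, $d_1\cdots d_r$ is square-full. So we may factor $d_i=d_i^-d_i^0d_i^+$,
where $d_i^+$ contains the primes that divide no earlier denominator, $d_i^-$
those that divide no later one, and $d_i^0$ the rest. Each prime has one first
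and one last appearance, whence $\prod d_i^+=\prod d_i^-$. From \eqref{coef} it
follows that
\begin{equation}\label{xi}
|c(\alpha_1)\cdots c(\alpha_r)|\le P^{-r}x_1\cdots x_r,\qquad\text{where}\qquad
x_i=\frac{H(\alpha_i)}{d_i^0(d_i^+)^2}.
\end{equation}
The $x_i$ depend on the order of the tuple, which we are free to choose.

\begin{lemma}\label{L5}
Every unpaired $r$-tuple can be rearranged so that
\[
\prod_{i=1}^r\max(1,x_i)\le h^{(1/2-1/4000)r}.
\]
\end{lemma}

\begin{proof}
Take logarithms to the base $h$. For each $i$ let $I_i=\{1,\dots,r\}\setminus\{i\}$
and $\lambda_i=\log_hH(\alpha_i)$. For $U\subset I_i$ put
\[
\bar U=I_i\setminus U,\qquad w_i(U)=\log_h\gcd\Big(d_i,\prod_{j\in U}d_j\Big).
\]
The function $w_i$ is increasing and subadditive, and
$\lambda_i\le\min(1,w_i(I_i))$ because $w_i(I_i)=\log_hd_i$. If $U$ is the set of
indices placed before $i$, then $\log_h\max(1,x_i)$ equals
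\[
\kappa_i(U)=\big(\lambda_i-w_i(I_i)+w_i(U)-w_i(\bar U)\big)_+ .
\]
This increases with $U$, and is at most $(\lambda_i-w_i(\bar U))_+\le1$. At most
one of $\kappa_i(U)$ and $\kappa_i(\bar U)$ is non-zero, and so
\begin{equation}\label{rev}
\kappa_i(U)+\kappa_i(\bar U)\le\big(\lambda_i-\min(w_i(U),w_i(\bar U))\big)_+ .
\end{equation}

Call $i$ a \emph{leaf}, with \emph{parent} $j\in I_i$, if $\lambda_i\ge4/5$ and
$w_i(I_i\setminus\{j\})<1/5$. In that case $w_i(\{j\})\ge3/5$, and so
$\kappa_i(U)=0$ whenever $j\notin U$. The parent is never itself a leaf. If it
were, its own parent would be $i$, since $w_j(\{i\})=w_i(\{j\})\ge3/5$. Every
prime in the denominator of $\alpha_i+\alpha_j$ divides $d_id_j$ and also a third
denominator, so this denominator would be less than $h^{2/5}$. But
$\|\alpha_i+\alpha_j\|\le2h^{-4/5}$, which forces $\alpha_i+\alpha_j=0$, a
contradiction.

Suppose that $i$ is not a leaf. Let $K_i(t)$ be the mean of $\kappa_i(U)$ when
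each element of $I_i$ is put into $U$ independently with probability $t$. We
claim that
\begin{equation}\label{int}
\int_0^1K_i(t)\,dt\le\frac12\Big(1-\frac1{810}\Big).
\end{equation}
When $t$ is uniform on $[0,1]$, the sets $U$ and $\bar U$ have the same
distribution. So the integral is half the mean of the left side of \eqref{rev},
and the claim is clear if $\lambda_i<4/5$.

If $\lambda_i\ge4/5$, list $I_i$ in any order. Let $U_1$ be the shortest initial
segment with $w_i(U_1)\ge1/10$, let $j$ be its last element, and let
$U_2=I_i\setminus U_1$. Since $w_i(I_i\setminus\{j\})\ge1/5$, we also have
$w_i(U_2)\ge1/10$. If $U_1$ is split at random into three parts, one of them has
weight at least $1/30$. By symmetry and monotonicity it follows that, for
$1/3\le t\le2/3$, we have $w_i(U\cap U_1)\ge1/30$ with probability at least
$1/3$. Independently, the same is true of $w_i(\bar U\cap U_2)$. Thus the right
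side of \eqref{rev} is at most $1-1/30$ with probability at least $1/27$, which
proves \eqref{int}.

Put $\beta=1/2000$, and order the indices by independent random times, uniform
on $[0,1]$ for the leaves and uniform on $[\beta,1]$ for the others. A leaf comes
after its parent with probability $(1-\beta)/2$, so the mean of its $\kappa_i$ is
at most $(1-\beta)/2$. If $i$ is not a leaf and has time $t$, then the other
indices precede it independently, each with probability at most $t$. By
monotonicity and \eqref{int}, the mean of $\kappa_i$ is at most
\[
\frac1{1-\beta}\int_\beta^1K_i(t)\,dt\le\frac{1-1/810}{2(1-\beta)}
\le\frac{1-\beta}2 .
\]
Hence some order has $\sum_i\kappa_i\le(1-\beta)r/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P4}]
By \eqref{xi} and Lemma~\ref{L5},
\begin{equation}\label{Br}
B_r\le r!\,P^{-r}h^{(1/2-1/4000)r}
\sum_{\alpha_1+\dots+\alpha_r=0}\ \prod_{i=1}^r\min(1,x_i).
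\end{equation}
We choose the $\alpha_i$ one at a time, each together with the factorization of
its denominator. Suppose that $\alpha_1,\dots,\alpha_{i-1}$ are given. The prime
factors of $d_i^-d_i^0$ are at most $J$ in number, and come from a known set of
at most $rJ$ primes. So there are at most $(2\e r)^J$ choices for the pair
$(d_i^-,d_i^0)$.

No later denominator has a factor in common with $d_i^-$, and so neither does the
denominator of $\alpha_1+\dots+\alpha_i$. This determines the part $\theta$ of
the partial fraction decomposition of $\alpha_i$ that has denominator $d_i^-$.
Thus
\[
\alpha_i=\theta+\frac b{d_i^0d_i^+},\qquad(b,d_i^0d_i^+)=1,
\]
and we must sum $\min(1,x_i)$ over $b$ and $d_i^+$.

If $D\le d_i^+<2D$, then these points are spaced at least $\Delta=1/(4d_i^0D^2)$
apart modulo $1$, and $x_i\le4\Delta H(\alpha_i)$. Their contribution is
therefore at most $2+8\int_0^{1/2}H(t)\,dt\ll L$. Summing over dyadic ranges, we
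find that the $d_i^+\le h$ contribute $O(L^2)$.

For a fixed $d_i^+>h$ the points are spaced at least $1/(d_i^0d_i^+)$ apart, so
$\sum_bH(\alpha_i)\ll h+d_i^0d_i^+L\ll d_i^0d_i^+L$. These $d_i^+$ therefore
contribute $\ll L\sum_{d|q}1/d\le L/P$.

Altogether each step costs a factor $O((2\e r)^JL^2/P)$, which is at most
$h^{\eta+o(1)}$ because $r\le L$. Inserting this into \eqref{Br}, we get
$B_r^{1/r}\le h^{1/2-1/4000+\eta+o(1)}\le h^{1/2-\eta}$.
\end{proof}

It is Lemma~\ref{L5} that allows $k$ to grow. Earlier treatments sum over the
$2^k$ possible sets of denominators that a prime may divide, and pay for this
with factors such as the $P^{-2^k}$ in \eqref{MS}; see also \cite{BM}. Here we
save a fixed power of $h$ for \emph{each} unpaired fraction, and this absorbs the
cost of deciding how the primes are shared. Counting fractions through their
spacing is also a step in \cite{BK}. In Proposition~\ref{P3}, the introduction of
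random signs is due to Bourgain \cite{Bou} (see \cite[Chapter 10]{OD}), and the
proof of \eqref{Mj} follows a method used for subgraph counts in \cite{JOR}.

For the applications we need moduli with $1/P$ larger than any power of $L$. The
primes greater than $h$ turn out to be harmless, by an argument familiar from
occupancy problems \cite{VM}.

\begin{proposition}\label{P6}
Let $q$ be any square-free number, and let $q_1$ be the product of its prime
factors up to $h$. For all $k\ge2$,
\[
\|X_q\|_k\le2\|X_{q_1}\|_k+O\big(\sqrt{kh/P}+k/P\big).
\]
\end{proposition}

\begin{proof}
Fix $n$ modulo $q_1$, and introduce the other primes one at a time. Consider the
polynomial $G(t)=\E(1+t)^S=\sum_j\E\binom Sjt^j$, which is initially a power of
$1+t$. A prime $p>h$ spares any given $j$ survivors with probability $1-j/p$, so
it replaces $G$ by $\widetilde G=G-tG'/p$. Now $pt^{p-1}\widetilde G(1/t)$ is the
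derivative of the polynomial $t^pG(1/t)$. By Rolle's theorem all the zeros
therefore remain real. Hence $\E t^S$ is a product of linear factors with
non-negative coefficients, and $S$ is distributed as a sum of independent
variables with values in $\{0,1\}$.

The conditional mean of $S$ is $\nu=P(h+X_{q_1})$, and Bernstein's inequality
bounds the conditional norm $\|S-\nu\|_k$ by $O(\sqrt{k\nu}+k)$. Since
$X_q-X_{q_1}=(S-\nu)/P$, averaging over $n$ modulo $q_1$ gives
\[
\|X_q-X_{q_1}\|_k\ll\sqrt{k(h+\|X_{q_1}\|_k)/P}+k/P .
\]
The result follows from the inequality between the arithmetic and geometric
means.
\end{proof}

We have $q_1/\phi(q_1)\ll L$, so Theorems~\ref{T1} and~\ref{T2} apply to $q_1$.
In particular the bound of Montgomery and Vaughan holds with the Gaussian
dependence on $k$: for \emph{every} $q$, and $k\le L^{1-\epsilon}$,
\[
\|S-hP\|_k\ll\sqrt{khP}+k .
\]
Theorem~\ref{T2} gives control of exponential moments. We write
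\[
\cL(h)=\exp\big(\sqrt{\log h\log\log h}\big).
\]

\begin{proposition}\label{P7}
Fix $\epsilon>0$. If $1/P\le\cL(h)^{10}$, and $s$ is real with
$|s|\le\cL(h)^{\sqrt2-\epsilon}$, then
\[
1\le\E\exp(sX/h)\le1+h^{-1+o(1)} .
\]
\end{proposition}

\begin{proof}
The lower bound is Jensen's inequality. Since $\E X=0$, for the upper bound it is
enough to estimate
\[
\sum_{r\ge2}b_r^r,\qquad\text{where}\qquad b_r=\frac{\e|s|\,\|X\|_r}{rh}.
\]
We use Theorem~\ref{T2} together with Proposition~\ref{P6}. For $r\le L$ we have
$\|X\|_r\le\|X\|_{\lceil L\rceil}\le h^{1/2+o(1)}$, so these terms contribute at
most $h^{-1+o(1)}$.

For $L<r\le\cL(h)^{20}$ put $u=L/\log(rL)$. Then $\log u\ge(\frac12-o(1))\log L$,
and so
\[
\log r+u\log u\ge\log(rL)+\Big(\frac12-o(1)\Big)\frac{L\log L}{\log(rL)}-\log L
\ge(\sqrt2-o(1))\sqrt{L\log L}.
\]
Thus $b_r\le\cL(h)^{-\epsilon+o(1)}+h^{-1/2+o(1)}\le\e^{-2}$. For
$r>\cL(h)^{20}$ the trivial bound $|X|\le h/P$ also gives $b_r\le\e^{-2}$. So the
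terms with $r>L$ contribute $O(h^{-2})$.
\end{proof}

We turn to the singular series of a finite set $\cH$ of integers,
\[
\Sg(\cH)=\prod_p\Big(1-\frac{|\cH\bmod p|}p\Big)\Big(1-\frac1p\Big)^{-|\cH|}.
\]
Let $T_k(h)$ be the sum of $\Sg(\{m_1,\dots,m_k\})$ over all $k$-tuples of
distinct integers in $[1,h]$. Gallagher \cite{Ga} proved that $T_k(h)\sim h^k$
for fixed $k$, and this is why the Hardy--Littlewood conjectures lead to Poisson
statistics for the primes. Kuperberg \cite{Ku} extended his result to
$k\le L^{1/2-\epsilon}$, and conjectured that it holds for $k\ll L^2$. The true
range is much longer.

\begin{theorem}\label{T8}
Fix $\epsilon>0$. Uniformly for $k\le\cL(h)^{\sqrt2-\epsilon}$ we have
\[
T_k(h)=h^k\big(1+O(h^{-1+\epsilon})\big).
\]
On the other hand, $T_k(h)/h^k\to\infty$ uniformly for
$\cL(h)^{\sqrt2+\epsilon}\le k\le h^{1-\epsilon}$.
\end{theorem}

\begin{proof}
Let $y\ge h^2$ and $q=\prod_{p\le y}p$. If $\cH\subset[1,h]$ has $k$ elements,
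then each prime $p>h$ contributes a factor at most $1$ to $\Sg(\cH)$, and the
primes $p>y$ together contribute $\exp(O(k^2/y))$. Hence
\begin{equation}\label{sing}
\Sg(\cH)=\e^{O(k^2/y)}P^{-k}\,
\mathbb P\big((n+m,q)=1\text{ for all }m\in\cH\big),
\end{equation}
and so
\begin{equation}\label{Tk}
T_k(h)=\e^{O(k^2/y)}P^{-k}\,\E\,S(S-1)\cdots(S-k+1).
\end{equation}
Take $y=h^2$, so that $1/P\ll L$, and observe that
\[
(h+X-k/P)_+^k\le P^{-k}S(S-1)\cdots(S-k+1)\le h^k\exp(kX/h).
\]
By Jensen's inequality the left side has mean at least $(h-k/P)^k$. The first
assertion now follows from Proposition~\ref{P7}.

For the second, apply \eqref{maier} with $z=\cL(h)^{1/\sqrt2}$. Here
$v\log v\sim\sqrt{(L\log L)/2}$, so there is a residue class modulo $q_0$ on
which $X$ has mean at least $\Delta h$, where
$\Delta=\cL(h)^{-1/\sqrt2-\epsilon/2}$. This class has probability at least
$\e^{-2z}$, and $k/P=o(\Delta h)$. Using Jensen's inequality on the class, we get
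\[
T_k(h)\gg\e^{-2z}(h+\Delta h-k/P)^k\ge h^k\exp(k\Delta/4-2z).
\]
As $k\Delta\ge z\,\cL(h)^{\epsilon/2}$, the exponential tends to infinity.
\end{proof}

The scale $\cL$ first appeared in this subject in the work of Jha \cite{Jha} on
gaps between primes, and the proof of our second assertion uses Maier's
irregularities in the same way as he does. Consider the following form of the
Hardy--Littlewood conjectures, with $0<c<1$ fixed: uniformly for
$\cH\subset[0,(\log x)^{1+c}]$ with $|\cH|\le(\log x)^c$,
\begin{equation}\label{HL}
\#\{n\le x:\ n+m\text{ is prime for all }m\in\cH\}
=\Sg(\cH)\int_2^x\frac{dt}{(\log t)^{|\cH|}}+O\big(x\e^{-(\log x)^c}\big).
\end{equation}
Under hypotheses of this type, Jha proved that the proportion of prime gaps
exceeding $\lambda\log x$ is asymptotic to $\e^{-\lambda}$ for
$\lambda\le\cL(\log x)^{1/\sqrt7}$. He also proved that this is false when
$\cL(\log x)^{\sqrt2+o(1)}\le\lambda\le(\log x)^{o(1)}$. We can fill the gap
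between his two exponents.

\begin{theorem}\label{T9}
Assume \eqref{HL}, and fix $\epsilon>0$. Uniformly for
$1\le\lambda\le\cL(\log x)^{\sqrt2-\epsilon}$ we have
\[
\#\{p_n\le x:\ p_{n+1}-p_n>\lambda\log x\}
=\frac{x\e^{-\lambda}}{\log x}\Big(1+O\big((\log x)^{-1/2+\epsilon}\big)\Big).
\]
\end{theorem}

\begin{proof}
Let $N(h)$ be the number of $n\le x$ for which $(n,n+h]$ contains no prime. We
first show that if $h=\lambda\log x$ is an integer, with
$1/2\le\lambda\le2\cL(\log x)^{\sqrt2-\epsilon}$, then
\begin{equation}\label{Nh}
N(h)=x\e^{-\lambda}\big(1+O((\log x)^{-1+o(1)})\big).
\end{equation}
Put $K=\lfloor\cL(\log x)^2\rfloor$, so that $K=(\log x)^{o(1)}$ and
$\lambda L=o(K)$. For $\cH\subset[1,h]$ we have $\Sg(\cH)\le(CL)^{|\cH|}$, with
$C$ absolute. So for $\sqrt x\le t\le x$ the numbers
\[
\tau_k(t)=\frac{T_k(h)}{k!(\log t)^k}\le\frac{(2C\lambda L)^k}{k!}
\]
satisfy $\tau_K(t)\le\e^{-K}$ and $\sum_{k\le K}\tau_k(t)\le\e^K$. Apply the
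Bonferroni inequalities, stopping at the $K$th term, and then use \eqref{HL}. The
errors from \eqref{HL} total $O(h^Kx\e^{-(\log x)^c})$, and the range
$t<\sqrt x$ contributes $O(x^{1/2+o(1)})$. Thus
\[
N(h)=\int_{\sqrt x}^x\sum_{k<K}(-1)^k\tau_k(t)\,dt+O(x\e^{-K}).
\]

Now use \eqref{Tk} with $y=\exp(K^2)$, for which $1/P\asymp K^2$. Writing
$\theta=1/(P\log t)=(\log x)^{-1+o(1)}$, we get
\[
\tau_k(t)=\theta^k\,\E\binom Sk\big(1+O(K^2/y)\big)\qquad(k\le K).
\]
The binomial series for $(1-\theta)^S$, cut off before its $K$th term, has error
at most $\theta^K\binom SK$. So the integrand above equals
$\E(1-\theta)^S+O(\e^{-K})$. Moreover
\[
(1-\theta)^S=\e^{-s}\exp(-sX/h),\qquad
s=-Ph\log(1-\theta)=\frac h{\log t}\big(1+O(\theta)\big).
\]
Since $s\le3\lambda\le\cL(h)^{\sqrt2-\epsilon/2}$, Proposition~\ref{P7} shows
that
\[
\E(1-\theta)^S=\e^{-h/\log t}\big(1+O((\log x)^{-1+o(1)})\big).
\]
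Finally $\int_{\sqrt x}^x\e^{-h/\log t}dt=x\e^{-\lambda}(1+O(\lambda/\log x))$,
and \eqref{Nh} follows.

Let $M(h)$ be the number of $p_n\le x$ with $p_{n+1}-p_n>h$. Then $M$ is
non-increasing, and $M(h)=N(h)-N(h+1)+O(1)$. Taking
$g=\lfloor\sqrt{\log x}\rfloor$, we deduce that
\[
\frac{N(h)-N(h+g)}g-O(1)\le M(h)\le\frac{N(h-g)-N(h)}g+O(1).
\]
The theorem follows on inserting \eqref{Nh} with $h=\lfloor\lambda\log x\rfloor$.
\end{proof}

For longer intervals, Montgomery and Soundararajan \cite{MS} work with the
centred series
$\Sg_0(\cH)=\sum_{\mathcal I\subset\cH}(-1)^{|\cH\setminus\mathcal I|}
\Sg(\mathcal I)$, and with its sum $R_k(h)$ over $k$-tuples of distinct integers
in $[1,h]$. They show that
\[
R_2(h)=-h\log h+c_0h+O(h^{1/2+\epsilon}),\qquad c_0=2-\gamma-\log2\pi,
\]
and they evaluate $R_k(h)$ for each fixed $k$. Theorem~\ref{T1} makes their
formula uniform.

\begin{corollary}\label{C10}
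Fix $0<\epsilon\le10^{-4}$. Uniformly for $2\le k\le L^{1-\epsilon}$,
\[
R_k(h)=\mu_k(-h\log h+c_0h)^{k/2}+O\big(h^{k/2-\epsilon^2/4}\big).
\]
\end{corollary}

\begin{proof}
Take $y=h^{2k}$ in \eqref{sing}, so that $1/P\ll L^2$, and put $Q=1/P-1$. Up to
an error $O(1)$, the sum $R_k(h)$ is then $k!$ times the coefficient of $s^k$ in
the mean of
\[
(1+Qs)^S(1-s)^{h-S}=\exp\big(Xa(s)+hb(s)\big),
\]
where
\[
a(s)=P\log\frac{1+Qs}{1-s},\qquad b(s)=a(s)+\log(1-s).
\]
As $a(0)=0$, we may take this coefficient in
$\e^{hb(s)}\sum_{j\le k}V_ja(s)^j/j!$ instead. On the circle $|s|=\sqrt{P/h}$ we
have
\[
a(s)=s\big(1+O((hP)^{-1/2})\big),\qquad hb(s)=-hQs^2/2+O((hP)^{-1/2}).
\]
By Theorem~\ref{T1} and \eqref{var}, our function is there equal to
\[
\e^{-hQs^2/2}\sum_{j\le k}\mu_jV_2^{j/2}\frac{s^j}{j!}+O(h^{-\epsilon^2/3}).
\]
The main term agrees with $\exp((V_2-hQ)s^2/2)$ up to degree $k$. So Cauchy's
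formula gives
\[
R_k(h)=\mu_k(V_2-hQ)^{k/2}+O\big(k!\,(h/P)^{k/2}h^{-\epsilon^2/3}\big).
\]
It remains to note that $V_2-hQ=R_2(h)+O(1)$ by \eqref{sing}, and that
$L^{O(k)}=h^{o(1)}$.
\end{proof}

Our last application concerns the size of Maier's irregularities in the primes
themselves. Let $h=\lfloor\exp((\log x)^\tau)\rfloor$, with $\tau$ fixed. For
$0<\tau<1/2$, Granville and Soundararajan \cite[Theorem 1.5]{GSu} showed that
$|\vartheta(x+h)-\vartheta(x)-h|$ is sometimes as large as $h^{1-\tau+o(1)}$, and
they suggested that this may be best possible. We can confirm the suggestion in
the model of Banks, Ford and Tao \cite{BFT}. There one chooses independent
uniform residues $a_p\bmod p$, and lets $z(t)$ be the largest prime with
$\prod_{p\le z(t)}(1-1/p)^{-1}\le\log t$. The primes are modelled by the set
$\mathcal R$ of integers $m\ge\e^2$ with $m\not\equiv a_p\pmod p$ for all
$p\le z(m)$.

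\begin{corollary}\label{C11}
Fix $0<\tau<1$. Almost surely, as $x\to\infty$ through the integers,
\[
\big|\log x\cdot\#(\mathcal R\cap(x,x+h])-h\big|\le h^{\max(1/2,\,1-\tau)+o(1)}.
\]
\end{corollary}

\begin{proof}
Take $q=\prod_{p\le z(x)}p$. By Mertens' theorem $z(x)=x^{\e^{-\gamma}+o(1)}$.
Hence $1/P=(1+O(x^{-1/2}))\log x\ll L^{1/\tau}$. Also there is at most one prime
in $(z(x),z(x+h)]$, and such a prime exceeds $h$. So the quantity to be bounded
differs by $O(\log x)$ from a variable distributed as $|X|$.

Fix $\epsilon>0$, and let $k=\lceil\max(L,3\log x/(\epsilon L))\rceil$. Then
$\log(kL)\sim\max(2,1/\tau)\log L$, and Theorem~\ref{T2} gives
$\|X\|_k\le h^{\max(1/2,1-\tau)+o(1)}$. The probability that
$|X|>h^\epsilon\|X\|_k$ is at most $h^{-\epsilon k}\le x^{-3}$. Now apply the
Borel--Cantelli lemma.
\end{proof}

We have determined the order at which the moments cease to be Gaussian only up to
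a factor $(\log h)^{o(1)}$, and it would be interesting to know it
asymptotically. One may also ask how $T_k(h)/h^k$ behaves inside the window
$k=\cL(h)^{\sqrt2+o(1)}$.

\end{document}
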